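# Submodular function minimization needs more than n log n queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every deterministic algorithm that minimizes a submodular function on $n$ elements makes $\Omega(n\log^2 n/\log\log n)$ evaluation queries. The best previous lower bound was $\Omega(n\log n)$. We also prove that every bounded-error randomized algorithm makes $\Omega(n\log n)$ queries. This answers a question of Chakrabarty, Graur, Jiang and Sidford, who asked for a superlinear randomized lower bound.

## 1. Introduction

A function $f:2^V\to\mathbb R$ is *submodular* if $f(S)+f(T)\ge f(S\cap T)+f(S\cup T)$ for all $S,T\subseteq V$. In submodular function minimization (SFM), an algorithm adaptively queries exact values $f(S)$ and must find a minimizer or the minimum value. We count only queries, as a function of $n=|V|$.

**Previous results.** Harvey [6] proved a lower bound of $n$ queries. Graur, Pollner, Ramaswamy and Weinberg [5] raised it to $2n$. Chakrabarty, Graur, Jiang and Sidford [1] then proved that deterministic algorithms need $\frac n2\log_2\frac n4$ queries. Ene and Nguyen [3], writing in October 2026, list this as the best known lower bound.

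For randomized algorithms, an $\Omega(n)$ lower bound follows from Chakrabarty, Lee, Sidford and Wong [2]. A superlinear bound was posed as an open question in [1], and we know of no later progress on it.

The best upper bound is $O(n^2\log n)$ queries. It is due to Jiang [7] and is achieved in polynomial time in [3].

**New results.** Let $\mathcal S(V)$ be the set of submodular functions on $V$ with $f(\emptyset)=f(V)=0$. Our bounds hold already for deciding whether a given $f\in\mathcal S(V)$ is nonnegative. Any SFM algorithm decides this with at most one extra query.

> **Theorem 1.** Every deterministic algorithm that decides whether $f\in\mathcal S([n])$ is nonnegative makes $\Omega\!\left(n\log^2 n/\log\log n\right)$ queries in the worst case.

> **Theorem 2.** Every randomized algorithm that decides this with error probability at most $1/3$ makes $\Omega(n\log n)$ queries in the worst case.

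These results concern general SFM, the first item of the main theorem of [5]. We make no claim about the two "non-trivial minimizer" variants studied there. As in [1], there is no restriction on the precision of function values.

**Idea of Theorem 1.** We borrow from [1] the idea of a *gate*: a few hidden elements that a query must set correctly before it sees the rest of the function. In [1], finding a gate costs $\Theta(\log n)$ queries per hidden element, and each element is then used up. This gives $n\log n$.

We make most hidden elements reusable. One stage of our construction has a gate of $O(\log\log n)$ elements and a *mask* of $\Theta(\log^2 n)$ elements. For $\Theta(\log^3 n/\log\log n)$ queries, the mask exactly cancels every trace of the gate in the answers.

The gate elements are used up, but each mask element only receives a label, "low" or "high". When almost all elements are labelled, we recurse separately on the low half and on the high half. A typical element therefore serves in $\Theta(\log n)$ masks, and each use costs the algorithm $\Omega(\log n/\log\log n)$ queries.

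**Notation.** Logarithms are base 2, $\lambda=\log n$, and $n$ is sufficiently large. We write $\mathbf 1[\cdot]$ for an indicator, $\|f\|=\max_S|f(S)|$, and $w(S)=\sum_{v\in S}w_v$. Let $\mathcal S_1(V)=\{f\in\mathcal S(V):\|f\|\le1\}$. For fixed sets $X$ and $Y$, the function $\mathbf 1[X\not\subseteq S]$ is submodular and nonincreasing in $S$, and $\mathbf 1[S\cap Y\ne\emptyset]$ is submodular and nondecreasing.

## 2. Building blocks

The first lemma is standard (cf. [8]).

**Lemma 1.** Let $\ell_0,\dots,\ell_s$ be submodular, and suppose each difference $\ell_{i+1}-\ell_i$ is nonincreasing under inclusion. Then $\min_i\ell_i$ is submodular.

*Proof.* Let the minimum be attained by $\ell_i$ at $S$ and by $\ell_j$ at $T$. By symmetry assume $i\le j$. Then
$$
\begin{aligned}
\ell_i(S\cap T)+\ell_j(S\cup T)&=\ell_i(S\cap T)+\ell_i(S\cup T)+(\ell_j-\ell_i)(S\cup T)\\
&\le \ell_i(S)+\ell_i(T)+(\ell_j-\ell_i)(T)=\ell_i(S)+\ell_j(T).\qquad\square
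\end{aligned}
$$

The next lemma joins two functions so that each query sees at most one of them.

**Lemma 2 (gluing).** Let $V=R\sqcup R'$ and $\delta>0$. Let $w\in\mathbb R^V$ satisfy $w_v\le-\delta$ on $R$ and $w_v\ge\delta$ on $R'$, and let $C\ge\|w\|_1+\delta$. Let $g\in\mathcal S(R)$ and $g'\in\mathcal S(R')$ have norm at most $\delta/2$. Define
$$
f(S)=\begin{cases}g(S)&\text{if }S\subseteq R,\\ g'(S\setminus R)&\text{if }S\supseteq R,\\ C+w(S)&\text{otherwise.}\end{cases}
$$
Then $f\in\mathcal S(V)$ and $\|f\|\le 2C$. Moreover, $f\ge0$ if and only if $g,g'\ge0$.

*Proof.* The first two cases agree at $S=R$. The modular function $M(S)=C+w(S)$ takes values in $[\delta,2C]$, so $f\le M$ everywhere. All claims except submodularity are now immediate.

Let $S,T$ be incomparable sets. If both are comparable with $R$, then both are subsets of $R$ or both are supersets of $R$, and we use the submodularity of $g$ or $g'$. If neither is comparable with $R$, then
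$$f(S)+f(T)=M(S\cap T)+M(S\cup T)\ge f(S\cap T)+f(S\cup T).$$

It remains to consider $S$ incomparable with $R$ and $T$ comparable with $R$. If $T\subseteq R$, then
$$f(S\cup T)-f(S)\le w(T\setminus S)\le-\delta\le f(T)-f(S\cap T).$$
If $T\supseteq R$, then
$$f(S\cap T)-f(S)\le -w(S\setminus T)\le-\delta\le f(T)-f(S\cup T).\qquad\square$$

**Lemma 3 (gate).** Let $V=W\sqcup X\sqcup Y$ with $X,Y\neq\emptyset$. Let $\mu$ be a probability vector on $V$ whose entries are all at least $\delta>0$. Let $g\in\mathcal S(W)$ with $\|g\|\le\delta/2$. Put $\alpha(S)=\mathbf 1[X\not\subseteq S]$, $\beta(S)=\mathbf 1[S\cap Y\ne\emptyset]$, and
$$
\gamma(S)=\min\bigl\{\mu(S)+\beta(S),\ \ \alpha(S)+\beta(S)+g(S\cap W),\ \ 1-\mu(S)+\alpha(S)\bigr\}.
$$

(a) We have $\gamma\in\mathcal S(V)$, $\|\gamma\|\le2$, and $\gamma(X\cup T)\le g(T)$ for all $T\subseteq W$. If $g\ge0$, then $\gamma\ge0$.

(b) Suppose that $\mu(S)\le\frac12$ and $\alpha(S)=1$, or that $\mu(S)>\frac12$ and $\beta(S)=1$. Then
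$$\gamma(S)=\min\{\mu(S),1-\mu(S)\}+\alpha(S)\beta(S).$$

*Proof.* Call the three terms $\ell_0,\ell_1,\ell_2$. Each is submodular. Adding an element $v$ to $S$ changes $g(S\cap W)$ by at most $\delta\le\mu_v$. Hence $\ell_1-\ell_0=\alpha+g-\mu$ and $\ell_2-\ell_1=1-\mu-\beta-g$ are nonincreasing, and $\gamma$ is submodular by Lemma 1.

The three terms equal $(0,1,2)$ at $\emptyset$ and $(2,1,0)$ at $V$. They all lie above $-\frac12$, and $\ell_0\le 2$. They are nonnegative if $g$ is. Also $\ell_1(X\cup T)=g(T)$. This proves (a).

In the first case of (b), $\ell_0\le\frac12+\beta\le\ell_1$ and $\ell_0\le\frac32\le\ell_2$, so $\gamma=\mu+\beta$. In the second case, $\ell_2\le\frac12+\alpha\le\ell_1$ and $\ell_2\le\frac32\le\ell_0$, so $\gamma=1-\mu+\alpha$. $\square$

On the sets in (b), the only trace of the gate is the bit $\alpha(S)\beta(S)$. The following function will cancel this bit.

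**Lemma 4 (mask).** Let $A,B\subseteq V$ be disjoint, with $|B|=K$. Let $\sigma:2^B\to\{0,1\}$ be any function with $\sigma(\emptyset)=0$. Put
$$\psi(P)=|P|(2K-|P|)-\sigma(P),\qquad h(S)=\mathbf 1[A\not\subseteq S]\cdot\psi(S\cap B).$$
Then $h\in\mathcal S(V)$ and $0\le h\le K^2$. Also $h(S)=0$ whenever $A\subseteq S$ or $S\cap B=\emptyset$.

*Proof.* The function $c\mapsto c(2K-c)$ on $\{0,\dots,K\}$ has first differences at least $1$ and second differences equal to $-2$. The first and second differences of $\sigma$ have absolute value at most $1$ and $2$ respectively. So $\psi$ is nondecreasing and submodular, with $\psi(\emptyset)=0$ and $\psi\le K^2$.

We check that every marginal $h(S\cup\{v\})-h(S)$, for $v\notin S$, is nonincreasing in $S$.

- For $v\in B$, it is $\mathbf 1[A\not\subseteq S]$ times a marginal of $\psi$. Both factors are nonnegative and nonincreasing.
- For $v\in A$, it is $-\mathbf 1[A\setminus\{v\}\subseteq S]\,\psi(S\cap B)$, which is nonincreasing.
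- For all other $v$, it is zero.

So $h$ is submodular. The other claims are immediate. $\square$

## 3. One stage of the deterministic adversary

In Sections 3 and 4 we use the parameters
$$
K=\lceil\lambda^2\rceil,\quad m=\lceil n^{1/4}\rceil,\quad Q=\Big\lfloor\frac{K\lambda}{400\log\lambda}\Big\rfloor,\quad \Delta=(K+1)^2Q,\quad k=\lceil 8\ln(2Q)\rceil .
$$
For large $n$ they satisfy
$$
\Delta\le\lambda^8,\qquad m/\Delta\ge n^{1/5},\qquad k\le \frac K{2\lambda}\le \frac K8. \tag{1}
$$

**Lemma 5.** Let $U\subseteq V$ with $|U|\ge Km$. Fix a deterministic rule that chooses queries $S_1,\dots,S_Q\subseteq V$, each as a function of the earlier answers. Then there are pairwise disjoint sets $A,B,X,Y\subseteq U$ with $|A|=|B|=K$ and $|X|=|Y|=k$ such that the following holds. With $W=V\setminus(X\cup Y)$, there is a map $g\mapsto f_g$ from $\mathcal S_1(W)$ to $\mathcal S_1(V)$ with these properties:

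1. When the rule is run on $f_g$, its $Q$ queries and their answers do not depend on $g$.
2. The value $f_g(S)$ is determined by $S$ and $g(S\cap W)$.
3. If $g\ge0$, then $f_g\ge0$.
4. If $g(T)<0$, and either $A\subseteq T$ or $T\cap B=\emptyset$, then $f_g(X\cup T)<0$.

*Proof.* We first produce the answers and then build functions that agree with them.

**Step 1: answering the queries.** Fix disjoint sets $U_1,\dots,U_K\subseteq U$, each of size $m$. For a tuple $x\in U_1\times\dots\times U_K$ and a set $S$, let $p_x(S)=\{i:x_i\in S\}$.

The adversary maintains a nonempty family $\mathcal F$ of tuples, a set $I\subseteq[K]$ of *live* coordinates, and an element $a_i\in U_i$ for each $i\notin I$. Two invariants hold before every query and after the last one.

- **(I1)** For each $i\in I$ and $u\in U_i$, fewer than $|\mathcal F|/\Delta$ tuples of $\mathcal F$ have $x_i=u$.
- **(I2)** For each $i\notin I$, all tuples of $\mathcal F$ have the same $i$-th coordinate, and it differs from $a_i$.

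Initially $\mathcal F$ contains all $m^K$ tuples and $I=[K]$. The invariants hold because $m>\Delta$.

When $S_t$ is asked, define the *type* of $x\in\mathcal F$ to consist of three entries:

- the count $|p_x(S_t)|$;
- the least $s\le t$ with $p_x(S_s)=p_x(S_t)$;
- the least $i\in I$ with $x_i\notin S_t$, or "none" if there is no such $i$.

There are at most $\Delta$ types. Let $\mathcal G_t\subseteq\mathcal F$ be a largest class of tuples of the same type, and let $c_t$ be its count. Set $\eta_t=0$ if its third entry is "none" and $a_i\in S_t$ for all $i\notin I$. Otherwise set $\eta_t=1$. Put
$$\mu_t=\frac{4c_t}{5K}+\frac{|S_t|}{5|V|}.$$
The adversary answers
$$
\frac{\eta_t\,c_t(2K-c_t)+\min\{\mu_t,1-\mu_t\}}{K^2+2}. \tag{2}
$$

It then replaces $\mathcal F$ by $\mathcal G_t$. As long as (I1) fails for some pair $(i,u)$, it *freezes* coordinate $i$. This means that it keeps only the tuples with $x_i=u$, removes $i$ from $I$, and chooses $a_i\ne u$ among the values that coordinate $i$ takes in $\mathcal G_t$. Such a value exists: $\mathcal G_t$ is at least a $1/\Delta$ fraction of the family held before the query, and that family satisfied (I1). When this loop ends, both invariants hold again. (The loop resembles density restoration in lifting theorems [4].)

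**Step 2: few coordinates are frozen.** From now on, $\mathcal F$ and $I$ denote their values after all $Q$ queries. Let $j=K-|I|$. Each query and each freezing keeps at least a $1/\Delta$ fraction of the family. Together with (I2), this gives
$$m^K\Delta^{-Q-j}\le|\mathcal F|\le m^{K-j}.$$
Thus $j\log(m/\Delta)\le Q\log\Delta$. By (1), $j\lambda/5\le K\lambda/50$, so $j\le K/8$.

**Step 3: choosing $A$ and $B$.** Take any $b\in\mathcal F$. By (I1) and $K<\Delta$, some $z\in\mathcal F$ differs from $b$ in every live coordinate. Again by (I1), each live coordinate $i$ takes more than $\Delta\ge2$ values in $\mathcal F$. Choose one of these values $a_i\notin\{b_i,z_i\}$. The sets
$$A=\{a_1,\dots,a_K\},\qquad B=\{b_1,\dots,b_K\},\qquad Z=\{z_i:i\in I\}$$
are pairwise disjoint. The families only shrink, so $b,z\in\mathcal G_t$ for every $t$.

We claim that, for every $t$,
$$
|S_t\cap B|=c_t\qquad\text{and}\qquad \mathbf 1[A\not\subseteq S_t]=\eta_t. \tag{3}
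$$
The first equality holds because $b\in\mathcal G_t$. For the second, let $I_t$ be the live set when $S_t$ was asked. For every $i\in I_t$, the element $a_i$ is the $i$-th coordinate of some tuple in $\mathcal G_t$. So if the third entry of the type of $\mathcal G_t$ is an index $i$, then $a_i\notin S_t$. If that entry is "none", then $a_i\in S_t$ for all $i\in I_t$. The elements $a_i$ with $i\notin I_t$ are tested directly in the definition of $\eta_t$. This proves (3).

**Step 4: choosing $X$ and $Y$.** Call $t$ *light* if $\mu_t\le\frac12$, and *heavy* otherwise. We use $z\in\mathcal G_t$ and $j\le K/8$.

- If $t$ is light, then $c_t\le5K/8$, so $|Z\setminus S_t|\ge K/4$.
- If $t$ is heavy, then $c_t>3K/8$, so $|Z\cap S_t|\ge K/4$.

Consider at most $Q$ sets, each of size at least $K/8$, in a universe whose size is between $k$ and $K$. Some $k$-element set meets them all. Indeed, each step of the greedy algorithm hits at least $1/8$ of the remaining sets, and $Q(7/8)^k<1$.

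Apply this fact twice. First choose a $k$-set $X\subseteq Z$ that meets $Z\setminus S_t$ for every light $t$. Then choose a $k$-set $Y\subseteq Z\setminus X$ that meets $S_t$ for every heavy $t$. The second choice is possible because $K/4-k\ge K/8$. With $\alpha,\beta$ as in Lemma 3,
$$
\alpha(S_t)=1\ \text{ for light }t,\qquad\beta(S_t)=1\ \text{ for heavy }t. \tag{4}
$$

**Step 5: cancelling the gate.** Let $\sigma_t=\alpha(S_t)\beta(S_t)$. This bit depends only on $S_t\cap Z$.

For any $x\in\mathcal F$, we have $p_x(S_s)=p_x(S_t)$ exactly when the types of $\mathcal G_s$ and $\mathcal G_t$ have the same second entry. This condition does not depend on $x$. Applying it to $b$ and to $z$ gives
$$S_s\cap B=S_t\cap B\ \Longrightarrow\ S_s\cap Z=S_t\cap Z\ \Longrightarrow\ \sigma_s=\sigma_t.$$
If $S_t\cap B=\emptyset$, then $c_t=0$, so $S_t\cap Z=\emptyset$ and $\sigma_t=0$. Hence there is a function $\sigma:2^B\to\{0,1\}$ with $\sigma(\emptyset)=0$ and $\sigma(S_t\cap B)=\sigma_t$ for all $t$.

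If $\eta_t=0$, then the third entry of the type of $\mathcal G_t$ is "none", so $Z\subseteq S_t$ and $\sigma_t=0$. Therefore
$$
\eta_t\sigma_t=\sigma_t\quad\text{for all }t. \tag{5}
$$

**Step 6: the functions.** Let $h$ be the mask of Lemma 4 for $A,B,\sigma$. Let
$$\mu(S)=\frac{4|S\cap B|}{5K}+\frac{|S|}{5|V|},\qquad \delta=\frac1{5|V|}.$$
For $g\in\mathcal S_1(W)$, let $\gamma_g$ be the gate of Lemma 3 with inner function $\frac\delta2g$. Define
$$f_g=\frac{h+\gamma_g}{K^2+2}.$$
Lemmas 3(a) and 4 give $f_g\in\mathcal S_1(V)$ and properties 3 and 4. Property 2 holds by definition.

Finally, $\mu(S_t)=\mu_t$. By (3), (4) and Lemma 3(b),
$$
h(S_t)+\gamma_g(S_t)=\eta_t\bigl(c_t(2K-c_t)-\sigma_t\bigr)+\min\{\mu_t,1-\mu_t\}+\sigma_t .
$$
The terms involving $\sigma_t$ cancel by (5). So $f_g(S_t)$ equals the answer (2) for every $t$ and every $g$. This is property 1. $\square$

## 4. Proof of Theorem 1

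We define a promise problem $\mathcal P(p,u)$ that records the labels assigned so far. Its ground set has a known partition $V=L\sqcup H\sqcup U$ into low, high and unlabelled elements, with $|L|=|H|=p$ and $|U|=u$. Call $S\subseteq V$ *admissible* if $L\subseteq S$ or $S\cap H=\emptyset$.

Given $f\in\mathcal S_1(V)$, an algorithm must accept if $f\ge0$, and must reject if $f(S)<0$ for some admissible $S$. The *cost* of a deterministic algorithm is its largest number of queries on a nonnegative input. Let $D(p,u)$ be the least cost of a correct algorithm, and put $D(N)=D(0,N)$.

When $p=0$ every set is admissible. So it suffices to bound $D(n)$ from below.

**Lemma 6.** If $u\ge Km$, then $D(p,u)\ge Q+D(p+K,\,u-2K-2k)$.

*Proof.* Take an optimal algorithm for $\mathcal P(p,u)$. Apply Lemma 5 to its first $Q$ queries, adding dummy queries if it stops early. On $W$ use the labels $L'=L\cup A$ and $H'=H\cup B$. This defines a copy of $\mathcal P(p+K,u-2K-2k)$.

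If $g\ge0$, then $f_g\ge0$. Now suppose $g(T)<0$ for a set $T$ that is admissible for $(L',H')$. Then $f_g(X\cup T)<0$ by property 4, and $X\cup T$ is admissible for $(L,H)$ because $X\subseteq U$. So the algorithm's decision on $f_g$ is a correct decision for $g$.

Both decisions occur. The input $g=0$ must be accepted. For $a\in A$ and $b\in B$, the input $g(T)=\mathbf 1[b\in T]-\mathbf 1[a\in T]$ must be rejected. By property 1, the algorithm therefore cannot stop before making $Q$ queries.

We may hard-wire these $Q$ queries and their answers. By property 2, each later query to $f_g$ needs only one query to $g$. This gives an algorithm for the smaller problem with cost at most $D(p,u)-Q$. $\square$

**Lemma 7.** $D(p,u)\ge2D(p)$.

*Proof.* Let $g\in\mathcal S_1(L)$ and $g'\in\mathcal S_1(H)$. Extend $g'$ to $H\cup U$ by ignoring the elements of $U$. Glue $g/2$ and $g'/2$ by Lemma 2, with $R=L$, weights $\pm1$, $\delta=1$ and $C=|V|+1$. Divide the result by $2C$ to obtain $f\in\mathcal S_1(V)$.

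If $g,g'\ge0$, then $f\ge0$. Otherwise $f$ is negative on a subset or a superset of $L$, and such sets are admissible. A query to $f$ needs at most one query to one of $g,g'$. It remains to run the usual adversary argument for a conjunction.

Let $\tau$ be a finite list of queries and answers for $\mathcal P(0,p)$ that is consistent with some nonnegative input. Let $d(\tau)$ be the least cost of an algorithm when the inputs are restricted to those consistent with $\tau$. Then:

- $d(\emptyset)=D(p)$.
- If $d(\tau)>0$, then $\tau$ is also consistent with an input that has a negative value. Otherwise one could accept at once.
- Every query has an answer that keeps the list consistent with a nonnegative input and lowers $d$ by at most one. Otherwise, asking that query first would give cost less than $d(\tau)$.

Answer the queries to $g$ and to $g'$ in this way, keeping a separate list for each. After fewer than $2D(p)$ queries, one of the two lists still has $d>0$. The answers are then consistent both with an $f$ that must be accepted and with an $f$ that must be rejected. So the algorithm makes at least $2D(p)$ queries on some nonnegative input. $\square$

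*Proof of Theorem 1.* For $\sqrt n\le N\le n$, put
$$J=\Big\lfloor\frac{N-Km}{2K+2k}\Big\rfloor,\qquad N'=JK.$$
Starting from $D(0,N)$, we can apply Lemma 6 $J$ times, since at least $Km$ elements remain unlabelled throughout. Then Lemma 7 gives
$$
D(N)\ge \frac QK\,N'+2D(N'). \tag{6}
$$
By (1), and because $K(m+2)/\sqrt n=o(1/\lambda)$,
$$
\frac N2\ \ge\ N'\ \ge\ \frac N2\Big(1-\frac kK-\frac{K(m+2)}N\Big)\ \ge\ \frac N2\Big(1-\frac1\lambda\Big).
$$

Let $N_0=n$, $N_{t+1}=(N_t)'$ and $\rho=\lfloor\lambda/3\rfloor$. By induction, for all $t\le\rho$,
$$2^tN_t\ge n(1-1/\lambda)^t\ge\tfrac23n\qquad\text{and}\qquad N_t\ge\tfrac23n^{2/3}\ge\sqrt n.$$
Iterating (6) now yields
$$
D(n)\ \ge\ \frac QK\sum_{t=0}^{\rho-1}2^tN_{t+1}\ \ge\ \frac QK\cdot\frac{\rho n}3\ =\ (1-o(1))\,\frac{n\log^2n}{3600\log\log n}.\qquad\square
$$

## 5. Proof of Theorem 2

We again split the ground set recursively. This time Gaussian weights hide each split, and a block of size $N$ costs $\Omega(N)$ queries. As usual with real-valued oracles, algorithms are assumed to be measurable.

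### 5.1 A Gaussian estimate

**Lemma 8.** Let $w$ be a standard Gaussian vector in $\mathbb R^N$. Suppose a deterministic procedure makes at most $q\le N$ adaptive linear measurements $\langle a,w\rangle$ and outputs a set $T\subseteq[N]$ with $|T|\ge N/4$. The probability that $w\ge0$ on all of $T$, or $w\le0$ on all of $T$, is at most
$$2e^{-N/800}+2^{q/2}e^{-N/320}.$$

*Proof.* By Gram–Schmidt and padding, we may assume that the procedure uses exactly $q$ orthonormal vectors $u_1,\dots,u_q$, chosen adaptively. Let $y_j=\langle u_j,w\rangle$ and write $w=\sum_jy_ju_j+w^\perp$. By rotation invariance and induction on $j$, the vector $y$ is standard Gaussian in $\mathbb R^q$. Moreover, given $y$, the vector $w^\perp$ is standard Gaussian in the orthogonal complement of $u_1,\dots,u_q$.

Let $y'$ be an independent standard Gaussian vector in $\mathbb R^q$, and put $\omega=\sum_jy'_ju_j+w^\perp$. Given $y$, the set $T$ is fixed and $\omega$ is standard Gaussian in $\mathbb R^N$.

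A standard normal variable exceeds $1$ with probability more than $0.15$. By Hoeffding's inequality, except with probability $2e^{-|T|/200}\le2e^{-N/800}$, at least $|T|/10$ coordinates of $\omega$ in $T$ exceed $1$, and at least $|T|/10$ are below $-1$. In that case, $w$ can have one sign on $T$ only if $\|w-\omega\|_2^2\ge N/40$.

But $\|w-\omega\|_2^2=\|y-y'\|_2^2$ is distributed as $2\chi_q^2$, and $\mathbb E\,e^{\chi_q^2/4}=2^{q/2}$. By Markov's inequality, it is at least $N/40$ with probability at most $2^{q/2}e^{-N/320}$. $\square$

### 5.2 The hard distributions

In the rest of the paper, set
$$d=\lfloor\lambda/10\rfloor,\quad r=\lceil\lambda^2\rceil,\quad\delta=n^{-2},\quad\varepsilon=\frac\delta{2n},\quad C=2n^2.$$

**The tree.** We generate a binary tree in which each node $v$ has a block $V_v\subseteq[n]$ of size $N_v$. The root has block $[n]$. Nodes at depth $d$ are called *leaves*, and all other nodes are called *internal*.

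At an internal node $v$, draw a fresh standard Gaussian vector $w\in\mathbb R^{V_v}$. Put $R=\{i:w_i<0\}$ and $R'=V_v\setminus R$. Call $v$ *regular* if $\delta\le|w_i|\le n$ for all $i$ and $N_v/3\le|R|\le2N_v/3$.

An irregular node gets no children. At a regular node, draw uniformly random $r$-subsets $X\subseteq R$ and $Y\subseteq R'$. Its two children $v_0,v_1$ get the blocks $R\setminus X$ and $R'\setminus Y$.

By induction, each child has at least a quarter of its parent's size, and all blocks have size at least $n4^{-d}\ge n^{4/5}$. Blocks at the same depth are disjoint. So the probability that some node is irregular is at most
$$dn\bigl(\delta+2e^{-n^2/2}\bigr)+2^{d+1}e^{-n^{4/5}/18}=o(1).$$
If no node is irregular, the leaf blocks cover all but $2r2^d=o(n)$ elements.

**The functions.** Suppose each leaf $v$ is given a function $f_v\in\mathcal S(V_v)$ of norm at most $\frac12$. We define such a function at every node, working upwards. At an irregular node put $f_v=0$. At a regular node define, for $S\subseteq R$ and $T\subseteq R'$,
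$$
\begin{aligned}
G(S)&=\min\bigl\{|S|,\ \ N_v\mathbf 1[X\not\subseteq S]+f_{v_0}(S\setminus X)\bigr\},\\
G'(T)&=\min\bigl\{N_v\mathbf 1[T\cap Y\ne\emptyset]+f_{v_1}(T\setminus Y),\ \ |R'\setminus T|\bigr\}.
\end{aligned}
$$
The marginals of $f_{v_0}$ and $f_{v_1}$ lie in $[-1,1]$, so $G$ and $G'$ are submodular by Lemma 1. Comparing the two terms in each minimum shows that:

- $G(S)=f_{v_0}(S\setminus X)$ if $X\subseteq S$, and $G(S)=|S|$ otherwise;
- $G'(T)=f_{v_1}(T)$ if $T\cap Y=\emptyset$, and $G'(T)=|R'\setminus T|$ otherwise.

Hence $G\in\mathcal S(R)$ and $G'\in\mathcal S(R')$, and both have norm at most $n$.

Glue $\varepsilon G$ and $\varepsilon G'$ by Lemma 2, using $w,\delta,C$, and divide by $4C$. The result is $f_v\in\mathcal S(V_v)$, of norm at most $\frac12$. Explicitly,
$$
4Cf_v(S)=\begin{cases}\varepsilon f_{v_0}(S\setminus X)&\text{if }X\subseteq S\subseteq R,\\ \varepsilon f_{v_1}(S\setminus R)&\text{if }R\subsetneq S\subseteq V_v\setminus Y,\\ \Phi_w(S)&\text{otherwise,}\end{cases} \tag{7}
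$$
where
$$
\Phi_w(S)=\begin{cases}\varepsilon|S|&\text{if }S\subseteq R,\\ \varepsilon|V_v\setminus S|&\text{if }S\supsetneq R,\\ C+w(S)&\text{otherwise.}\end{cases} \tag{8}
$$
Note that $\Phi_w$ does not depend on $X$, on $Y$, or on the children.

**The two inputs.** Let $f^{+}$ be the root function when all leaf functions are zero. It is nonnegative.

To define $f^{-}$, use the same tree and draw an independent uniform element $e\in[n]$. If $e$ lies in a leaf block, give that leaf the function $\frac12(\mathbf 1[e'\in S]-\mathbf 1[e\in S])$, where $e'$ is the least other element of the block. All other leaf functions are zero. By (7), a negative value at a leaf produces a negative value at the root. So $f^-$ takes a negative value with probability $1-o(1)$.

**The path of a query.** A query $S\subseteq[n]$ starts at the root. At a regular node $v$, it moves to $v_0$ or to $v_1$ if $S\cap V_v$ falls in the first or the second case of (7), respectively. In the third case it *stops* at $v$. It also stops at irregular nodes and at leaves.

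If a query does not reach $v$, its answer does not depend on $f_v$. If it reaches $v$, its answer is a fixed positive multiple of $f_v(S\cap V_v)$.

### 5.3 Every node stops many queries

**Lemma 9.** Fix a deterministic algorithm with a finite query budget, and run it on $f^+$. With probability $1-o(1)$, uniformly over algorithms, the following holds at every internal node $v$: none of the first $\lceil N_v/2000\rceil$ queries that reach $v$ moves on to a child.

*Proof.* Extend the algorithm arbitrarily to answer sequences that never arise. Fix a position $v$ in the tree. Condition on all random choices outside the subtree of $v$, and suppose that they create $v$. This fixes $V_v$, fixes which sets reach $v$, and fixes the answers to all other sets. Put $N=N_v$ and $q=\lceil N/2000\rceil$.

Define an *ideal run*, in which queries that reach $v$ are answered using $\Phi_w$ in place of $4Cf_v$. End this run once $q$ queries have reached $v$. Let $S_1,S_2,\dots$ be the intersections of those queries with $V_v$. These sets depend only on $w$. Call $S_j$ *large* if
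$$S_j\subseteq R\ \text{ and }\ |S_j|\ge N/4,\qquad\text{or}\qquad S_j\supseteq R\ \text{ and }\ |V_v\setminus S_j|\ge N/4.$$

We first show that large queries are unlikely. Fix a sequence in $\{1,2,3\}^q$ that guesses which case of (8) applies to each $S_j$. A run that follows these guesses needs at most $q$ linear measurements of $w$. Also fix an index $j\le q$ and a choice between $S_j$ and its complement in $V_v$. Output the chosen set, or output $V_v$ if that set does not exist or has fewer than $N/4$ elements.

This defines $2q3^q$ procedures to which Lemma 8 applies. If the ideal run has a large query, one of these procedures outputs a set on which $w$ has one sign. So the probability of a large query is at most
$$2q3^q\bigl(2e^{-N/800}+2^{q/2}e^{-N/320}\bigr)=e^{-\Omega(N)}.$$

If $v$ is irregular, every query stops there. So fix a regular $w$ whose ideal run has no large query. The sets $X$ and $Y$ are still uniformly random.

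- If $S_j\subseteq R$, then $|S_j|\le\frac34|R|$, so $X\subseteq S_j$ has probability at most $(3/4)^r$.
- If $S_j\supsetneq R$, then $|V_v\setminus S_j|\le\frac34|R'|$, so $Y\cap S_j=\emptyset$ has probability at most $(3/4)^r$.

If none of these events occurs, every $S_j$ falls in the third case of (7). By induction on the queries, the real run then agrees with the ideal run, and all these queries stop at $v$.

The failure probability at $v$ is therefore at most $e^{-\Omega(n^{4/5})}+n(3/4)^r=n^{-\omega(1)}$. A union bound over the fewer than $2^d$ positions finishes the proof. $\square$

*Proof of Theorem 2.* Fix a deterministic algorithm that makes at most $dn/20000$ queries, and run it on $f^+$. Let $M$ be the total size of the leaf blocks that its queries reach.

Suppose the event of Lemma 9 holds. Every proper ancestor $v$ of a reached leaf has then stopped at least $N_v/2000$ queries. At each of the depths $0,\dots,d-1$, the blocks of these ancestors have total size at least $M$. Each query stops at only one node. So the algorithm made at least $dM/2000$ queries, which gives $M\le n/10$.

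The element $e$ is independent of the tree and of this run. Unless $e$ lies in a reached leaf block, the run on $f^-$ is identical to the run on $f^+$. Hence
$$\Pr[\text{accept }f^+]-\Pr[\text{accept }f^-]\le\tfrac1{10}+o(1).$$
Averaging over random coins gives the same bound for every randomized algorithm with this query budget.

An algorithm with error at most $1/3$ on every input makes this difference at least $\frac13-o(1)$. It must therefore make more than $dn/20000=\Omega(n\log n)$ queries. $\square$
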